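\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Fin}{\mathrm{Fin}}

\title{\bf Percolation at the uniqueness threshold on finitely presented groups}
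\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of infinite clusters of Bernoulli bond percolation at the uniqueness threshold $p_u$. Hutchcroft and Pan introduced a strong form of non-uniqueness at $p_u$, called being an \emph{obstacle to uniqueness}, and conjectured that it is governed by the first $\ell^2$-Betti number. We prove the following:
\begin{itemize}
\item Every finitely presented nonamenable group with vanishing first $\ell^2$-Betti number is an obstacle to uniqueness. In particular, \emph{every} Cayley graph of such a group has infinitely many infinite clusters at $p_u$.
\item A torsion-free, finitely presented, nonamenable group is an obstacle to uniqueness if and only if it is one-ended and has no hanging surface in the sense of JSJ theory.
\end{itemize}
The main argument is a Peierls estimate for area-minimizing walls between clusters, in which we count only the boundaries of pieces of wall. The construction that proves the ``only if'' statement also gives a Cayley graph with $p_u<1$, uniqueness at $p_u$, and a disconnected free minimal spanning forest. This disproves the remaining case of a conjecture of Benjamini and Schramm.
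\end{abstract}

\section{Introduction}

Let $G$ be a Cayley graph of an infinite, finitely generated group. In \textbf{Bernoulli bond percolation}, the edges of $G$ are declared \textbf{open} independently with probability $p$. We write $\omega_p$ for the open subgraph and call its components \textbf{clusters}. There are two thresholds $p_c\le p_u$ such that the number of infinite clusters is almost surely zero for $p<p_c$, infinite for $p_c<p<p_u$, and one for $p>p_u$ \cite{NS,HPS}. The thresholds coincide when the group is amenable \cite{BK}.

Solutions to two of the main problems that Benjamini and Schramm \cite{BS96} posed about this picture have appeared in recent preprints: there is no infinite cluster at $p_c$ when $p_c<1$ \cite{OAIcrit}, and $p_c<p_u$ in the nonamenable case \cite{OAIpu}. We will use neither result. Our subject is a third problem, that of deciding whether there is a unique infinite cluster at the \textbf{uniqueness threshold} $p_u$.

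Both answers occur. Groups with more than one end have $p_u=1$ and hence uniqueness at $p_u$, and Benjamini and Schramm \cite{BS01} proved uniqueness at $p_u$ for nonamenable, one-ended, planar Cayley graphs. Non-uniqueness was proved by Schonmann \cite{Sch} for the product of a tree and a line, by Peres \cite{Peres} and Gaboriau and Tucker-Drob \cite{GTD} for nonamenable products, and by Lyons and Schramm \cite{LS} for Kazhdan groups. Hutchcroft and Pan \cite{HP} added the groups that have an amenable $wq$-normal subgroup of exponential growth. All these proofs of non-uniqueness rely on property (T) or on some form of normality. Hutchcroft and Pan conjectured that the real cause is the vanishing of the first $\ell^2$-Betti number $\beta_1^{(2)}$, that is, the absence of non-constant harmonic functions of finite Dirichlet energy. Our first theorem proves this implication for finitely presented nonamenable groups.

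\begin{theorem}\label{thm:cayley}
Let $\Gamma$ be a finitely presented nonamenable group with $\beta_1^{(2)}(\Gamma)=0$. Then every Cayley graph of $\Gamma$ has infinitely many infinite clusters at $p_u$ almost surely.
\end{theorem}

The theorem covers, for example, the mapping class groups of closed surfaces of genus at least two. It also covers all nonamenable groups among the fundamental groups of closed aspherical $3$-manifolds and the torsion-free groups with two generators and one nontrivial relator.

\subsection{Classifying the obstacles to uniqueness}

We work in the relative framework of \cite{HP}. Let $G$ be a Cayley graph of a finitely generated group containing $\Gamma$. A cluster is \textbf{$\Gamma$-infinite} if it contains infinitely many elements of $\Gamma$, and $p_u(\Gamma;G)$ is the infimum of those $p$ for which there is almost surely exactly one such cluster. The group $\Gamma$ is an \textbf{obstacle to uniqueness} if this infimum is not attained for any $G$. Hutchcroft and Pan showed that a group is an obstacle whenever one of its $wq$-normal subgroups is. Their conjecture is that an infinite finitely generated group is an obstacle exactly when it is not virtually $\Z$ and has $\beta_1^{(2)}=0$.

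\begin{theorem}[Vanishing Betti number]\label{thm:betti}
Every finitely presented nonamenable group $\Gamma$ with $\beta_1^{(2)}(\Gamma)=0$ is an obstacle to uniqueness.
\end{theorem}

For torsion-free groups we can identify the obstacles exactly. The answer involves the following standard notion from the theory of JSJ decompositions.

\begin{defn}
A group has a \textbf{hanging surface} if it is the fundamental group of a finite graph of groups in which some vertex group is $\pi_1(\Sigma)$, where $\Sigma$ is a compact surface of negative Euler characteristic, and every incident edge group is conjugate into the fundamental group of a component of $\partial\Sigma$. We allow $\Sigma$ to be closed, in which case the whole group is $\pi_1(\Sigma)$.
\end{defn}

\begin{theorem}[Classification]\label{thm:class}
Let $\Gamma$ be a torsion-free, finitely presented, nonamenable group. Then $\Gamma$ is an obstacle to uniqueness if and only if it is one-ended and has no hanging surface.
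\end{theorem}

Thus, within this class, uniqueness at the threshold can only be caused by finite cuts or by a piece of the hyperbolic plane. The criterion is weaker than the vanishing of $\beta_1^{(2)}$. For instance, it holds for the fundamental group of a compact hyperbolic $3$-manifold with nonempty totally geodesic boundary, which has $\beta_1^{(2)}>0$. So only one half of the conjectured equivalence is correct.

\medskip
\noindent\textbf{Minimal spanning forests.}
Benjamini and Schramm conjectured that a nonamenable Cayley graph has uniqueness at $p_u$ exactly when its free minimal spanning forest is connected; see \cite[Conjecture 6.1]{LPS}, where the sufficiency of connectedness is proved. Hutchcroft and Pan observed that necessity fails for some free products, which have $p_u=1$, and left open the case $p_u<1$. The proof of Theorem~\ref{thm:class} settles this case.

\begin{theorem}\label{thm:fmsf}
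There is a Cayley graph of a finitely presented nonamenable group that has $p_u<1$, a unique infinite cluster at $p_u$, and a disconnected free minimal spanning forest.
\end{theorem}

\begin{remark}
We do not decide which amenable groups are obstacles. For their own Cayley graphs the question is answered by \cite{BK,OAIcrit}. Torsion-freeness is used only in the ``if'' direction of Theorem~\ref{thm:class}.
\end{remark}

\subsection{Walls between clusters}

Suppose that there is uniqueness at $p_u$, and let $q$ be slightly smaller. The large clusters of $\omega_q$ divide $\Gamma$ into territories, separated by \emph{walls} of small but positive density. A fixed set of $n$ edges runs close to these walls with probability at most about $e^{-\kappa n}$. We have no control over $\kappa$, so the usual Peierls sum over all pieces of wall is useless.

To get around this, we tighten the walls until they are area-minimizing, and show that this does not move them far. Since the walls form a sparse factor of i.i.d., they can be cut into arbitrarily large patches with relatively short rims. A minimal patch is roughly determined by its rim, so it suffices to sum over rims. We prove that there are only subexponentially many rims, unless $\Gamma$ carries an exponentially large family of one-dimensional walls resembling the geodesics of the hyperbolic plane. We call groups with no such family \emph{taut}. Such a family forces $\beta_1^{(2)}>0$, and in the torsion-free case it forces a hanging surface.

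For the converse, we embed a group with a hanging surface into a graph in which walls are very expensive except inside the surface. The walls then form a small, non-planar perturbation of percolation on a tree, and we show that they die out at the threshold.

The use of cochains to study percolation on finitely presented groups goes back to Babson and Benjamini \cite{BB}. Other sources are credited where they are used.

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:background} contains background and the definition of tautness. In Section~\ref{sec:cut} we cut sparse factors of i.i.d.\ into pieces, and in Section~\ref{sec:count} we count rims. In Section~\ref{sec:main} we prove that taut groups are obstacles. Section~\ref{sec:taut} gives two criteria for tautness and proves Theorems~\ref{thm:cayley} and~\ref{thm:betti}. Section~\ref{sec:hanging} treats hanging surfaces and proves Theorems~\ref{thm:class} and~\ref{thm:fmsf}.

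\section{Background}\label{sec:background}

Until the end of Section~\ref{sec:taut}, $\Gamma$ is a finitely presented nonamenable group with identity $o$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Cochains and tautness}

Fix a finite presentation of $\Gamma$ with generating set $S$ and relators of length at most three, and let $X$ be its Cayley complex. This is a simply connected $2$-complex with vertex set $\Gamma$, on which $\Gamma$ acts freely and cocompactly from the left. Any two edges of a face share an endpoint. An edge $e=(x,s)$ runs from $e^-=x$ to $e^+=xs$. Unless stated otherwise, balls $B_r(x)$, neighbourhoods $N_r(A)$ and edge boundaries $\partial A$ refer to the $1$-skeleton of $X$. Distances from an edge are measured from its set of endpoints.

We write $d$ for the coboundary operator and $C^i_c$ for the finitely supported, integer-valued $i$-cochains, on which $\Gamma$ acts by translation. Since $X$ is simply connected, a $1$-cochain $b$ with $db=0$ is of the form $df$, whatever its support and coefficient group. It follows that
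\begin{equation}\label{eq:oneend}
\text{if $\Gamma$ is one-ended, $b\in C^1_c$ and $db=0$, then $b=df$ for some $f\in C^0_c$.}
\end{equation}
By nonamenability there is $\iota>0$ such that
\begin{equation}\label{eq:cheeger}
\iota\|f\|_1\le\|df\|_1\qquad\text{for every }f\in C^0_c.
\end{equation}

\begin{defn}
Call $z\in C^2_c$ \textbf{trivial} if $z\in dC^1_c$, and let
\[
\Lambda_n(z)=\{g\in\Gamma:\ gz-z=db\text{ for some }b\in C^1_c\text{ with }\|b\|_1\le n\}.
\]
We say that $\Gamma$, with the chosen presentation, is \textbf{taut} if it is one-ended and
$\liminf_{n}\frac1n\log|\Lambda_n(z)|=0$ for every nontrivial $z\in C^2_c$.
\end{defn}

One should think of $z$ as the cross-section of a one-dimensional wall, and of $\Lambda_n(z)$ as the set of places that the wall can reach using $n$ edges. In a triangulation of the hyperbolic plane, the indicator of a single face violates the condition.

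\subsection{Factors of i.i.d.}

A random object is a \textbf{factor of i.i.d.} (FIID) if it is a measurable, $\Gamma$-equivariant function of i.i.d.\ labels indexed by $\Gamma$. We add further independent labels whenever we need them.

Suppose that $\Gamma$ acts freely on a set $Y$ with finitely many orbits. The \textbf{density} $\dens(A)$ of an invariant random subset $A\subseteq Y$ is the sum of $\P(y\in A)$ over orbit representatives $y$. We will often use the following consequence of the mass-transport principle \cite[Chapter 8]{LP}. If $A$ is invariantly partitioned into finite pieces and $A'\subseteq A$ is jointly invariant, then the pieces in which $A'$ occupies a proportion greater than $t$ have total density at most $\dens(A')/t$.

Bernoulli shifts of nonamenable groups have a spectral gap \cite{KT}. Decreasing $\iota$ if necessary, we therefore have
\begin{equation}\label{eq:gap}
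\iota\dens(A)\le\dens(\partial A)\qquad\text{for every FIID set $A\subseteq\Gamma$ with $\dens(A)\le1/2$.}
\end{equation}

\subsection{Percolation}

Let $G$ be a Cayley graph of a finitely generated group containing $\Gamma$. We give its edges independent uniform labels in $[0,1]$, call an edge \textbf{$t$-open} if its label is less than $t$, and write $K_t(v)$ for the cluster of $v$ in the $t$-open subgraph $\omega_t$. Since $\Gamma$ acts freely on the oriented edges of $G$, this coupling is FIID. We need two known results.

\begin{lemma}[{\cite[Lemma 4.1]{HP}}]\label{lem:HP}
Let $G$ be a Cayley graph of a finitely generated group, let $H$ be an infinite subgroup, and let $t\in(0,1)$. If $K$ is a random cluster of $\omega_t$ and the law of $(\omega_t,K)$ is $H$-invariant, then $K$ is almost surely the unique $H$-infinite cluster. In particular, there is a unique $H$-infinite cluster for every $t>p_u(H;G)$.
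\end{lemma}

\begin{lemma}[{\cite[Theorem 3.2]{BLS}}]\label{lem:BLS}
There are $\eps,h>0$ such that every invariant bond percolation on $X$ with edge marginals at least $1-\eps$ contains a jointly invariant subgraph that is nonempty with positive probability and has edge isoperimetric constant at least $h$.
\end{lemma}

\section{Cutting sparse factors of i.i.d.}\label{sec:cut}

The \textbf{rim} of a partition of a graph is the set of vertices that have a neighbour in a different piece.

\begin{prop}\label{prop:cut}
Let $\mathcal G$ be a locally finite graph on whose vertices $\Gamma$ acts freely with finitely many orbits, and let $\eps>0$. There is $a_0>0$ such that the following hold for every $N\ge1$ and every FIID subgraph $Z$ of $\mathcal G$ whose components are all infinite.
\begin{enumerate}
\item There is an FIID partition of $Z$ into finite connected pieces with at least $N$ vertices each.
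\item If $\dens(Z)\le a_0$, this partition can be chosen with rim of density at most $\eps\dens(Z)$.
\end{enumerate}
\end{prop}

It is important that $a_0$ does not depend on $N$. Cs\'oka, Mester and Pete \cite{CMP} on trees, and Fr\k{a}czyk \cite{Fra} on exact groups, showed that sparse FIID sets can be cut cheaply into finite pieces. We need no upper bound on the sizes of the pieces, and this lets us dispense with exactness. We follow Fr\k{a}czyk's idea of locating the labels responsible for a rare event, implemented here with the F\"ollmer drift \cite{Fol}.

\begin{lemma}\label{lem:psi}
Let $D\subseteq\Gamma$ be FIID with density $a\in(0,1/e]$. There is an FIID map $\psi:D\to\Gamma$ such that
\[
\P\bigl(x,y\in D,\ \psi(x)\ne\psi(y)\bigr)\le\frac{16a}{\sqrt{\log(1/a)}}\qquad\text{for all }x,y\in\Gamma.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:cut} given Lemma~\ref{lem:psi}]
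Any FIID partition of $Z$ into finite connected pieces can be coarsened to one as in (1). To see this, contract the pieces and choose an FIID maximal set of vertices at mutual distances greater than $2N$. Such a set is obtained in countably many rounds, by adding those available vertices whose fresh label is the smallest within distance $2N$. Now take the Voronoi cells of this set, breaking ties by labels of the centres. Starting from singletons proves (1).

For (2), fix an equivariant map $v\mapsto\bar v$ from the vertices of $\mathcal G$ to $\Gamma$, and let $D$ be the image of $Z$. Then $\dens(D)\le\dens(Z)$. The fibres of $\psi$ have finite expected size by mass transport. Partition $Z$ into the connected components of the fibres of $v\mapsto\psi(\bar v)$. By the lemma, the rim has density at most $C\dens(Z)/\sqrt{\log(1/a_0)}$. Coarsening does not enlarge the rim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:psi}]
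We may assume that the labels are functions of independent Brownian motions $(B^g_t)_{t\in[0,1]}$, $g\in\Gamma$, which generate a filtration $(\mathcal F_t)$. For an event $A$ of positive probability let $M^A_t=\P(A\mid\mathcal F_t)$. On $A$ this continuous martingale stays positive. The martingale representation theorem then gives $dM^A_t=M^A_t\sum_gv^A_t(g)\,dB^g_t$ on $A$, where $v^A$ is a random element of the Hilbert space $\ell^2(\Gamma;L^2[0,1])$.

Let $A'\subseteq A$ have positive probability. By Girsanov's theorem, $B$ has drift $v^{A'}$ under $\P(\cdot\mid A')$. It\^o's formula gives
\begin{equation}\label{eq:ito}
\log\frac{M^{A'}_t}{M^A_t}=\log\frac{\P(A')}{\P(A)}+Y_t+\tfrac12\langle Y\rangle_t,
\end{equation}
where $Y$ is a continuous local martingale under $\P(\cdot\mid A')$ with $Y_0=0$ and $\langle Y\rangle_1=\|v^{A'}-v^A\|^2$. The left side is nonpositive, so localization yields
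\begin{equation}\label{eq:drift}
\E\bigl[\|v^{A'}-v^A\|^2\bigm|A'\bigr]\le2\log\frac{\P(A)}{\P(A')}.
\end{equation}

Put $A_x=\{x\in D\}$, $v^x=v^{A_x}$ and $L=\log(1/a)$. The family $(v^x)_{x\in D}$ is equivariant, by uniqueness of the representation. Take $t=1$, $A'=A_x$ and $A$ the whole space in \eqref{eq:ito}. This gives $L=Y_1+\frac12\|v^x\|^2$ on $A_x$. Hence $v^x\ne0$ on $A_x$. Applying Chebyshev's inequality to $Y$, stopped when its quadratic variation exceeds $L$, gives $\P(\|v^x\|^2\le L\mid A_x)\le4/L$. Next, let $a'=\P(A_x\cap A_y)$, which we may assume is positive. Comparing both $v^x$ and $v^y$ with $v^{A_x\cap A_y}$ by \eqref{eq:drift}, we get
\[
\E\bigl[\|v^x-v^y\|;A_x\cap A_y\bigr]\le2a'\sqrt{2\log(a/a')}\le2a.
\]
Define probability vectors $m_x(g)=\|v^x(g)\|^2/\|v^x\|^2$ on $\Gamma$. They satisfy $\|m_x-m_y\|_1\le4\|v^x-v^y\|/\|v^x\|$, and therefore
\[
\E\bigl[\|m_x-m_y\|_1;A_x\cap A_y\bigr]\le\frac{8a}{\sqrt L}+\frac{8a}{L}\le\frac{16a}{\sqrt L}.
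\]

Finally we use a standard coupling. Let $(\xi_g)$ be fresh independent exponential variables, and let $\psi(x)$ be the element $g$ minimizing $\xi_g/m_x(g)$. Given $m_x$ and $m_y$, the probability that $\psi(x)=\psi(y)=g$ is at least $\min\{m_x(g),m_y(g)\}/\sum_{g'}\max\{m_x(g'),m_y(g')\}$. So $\psi(x)\ne\psi(y)$ with conditional probability at most $\|m_x-m_y\|_1$.
\end{proof}

\section{Counting minimal walls}\label{sec:count}

This section is deterministic, and we assume throughout it that $\Gamma$ is taut.

For $V\subseteq\Gamma$ we regard the \textbf{wall} $\partial V$ as a graph, in which two edges are adjacent if they share an endpoint. The set $V$ and its wall are \textbf{minimal} if no finite modification of $V$ removes more edges from $\partial V$ than it adds. For finite $D\subseteq\partial V$, let $b_D\in C^1_c$ be the restriction of $d\one_V$ to $D$; the set $V$ is part of the data of $D$. The \textbf{rim} of $D$ is the set of its elements that are adjacent to $\partial V\setminus D$. Every face in the support of $db_D$ contains an edge of the rim. An \textbf{$\eps$-patch} is a finite connected subset $D$ of a minimal wall whose rim has at most $\eps|D|$ elements.

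\begin{prop}[Few rims]\label{prop:count}
For every $\delta>0$ there is $\eps>0$ such that, for all large $n$ and every edge $e_0$, the cochain $db_D$ takes at most $e^{\delta n}$ values as $D$ ranges over the $\eps$-patches of size $n$ containing $e_0$.
\end{prop}

\subsection{Two properties of minimal walls}

\begin{lemma}\label{lem:minimal}
Let $D$ be a finite subset of a minimal wall.
\begin{enumerate}
\item If $b\in C^1_c$ and $db=db_D$, then $\|b\|_1\ge|D|$. In particular, all components of a minimal wall are infinite.
\item If $D^*$ is another such set, with $|D^*|=|D|=n$ and $db_{D^*}=db_D$, then for each $r\ge1$ all but $Cn/r$ edges of $D^*$ lie within distance $r$ of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $D\subseteq\partial V$. By \eqref{eq:oneend}, $b=b_D-df$ for some $f\in C^0_c$. Truncating $\one_V-f$ to $[0,1]$ gives the indicator of a finite modification of $V$, and does not increase the gradient along any edge. Hence $\sum_e(|d\one_V-df|-|d\one_V|)(e)\ge0$. On each edge we have $|b_D-df|-|b_D|\ge|d\one_V-df|-|d\one_V|$, and summing gives $\|b\|_1\ge|D|$. A finite component $D$ would have $db_D=0$, contradicting this with $b=0$.

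(2) Write $b_{D^*}-b_D=df$, where $\|f\|_1\le2n/\iota$ by \eqref{eq:cheeger}. For $1\le t\le r$, let $A_t$ be the set of vertices at distance at least $t$ from $D$. The cochain $b_{D^*}-d(f\one_{A_t})$ vanishes on edges with both endpoints in $A_t$, and equals $b_{D^*}$ on edges with neither endpoint in $A_t$. By (1), the number of edges of $D^*$ with both endpoints in $A_t$ is therefore at most $C\sum_{x\in A_t\setminus A_{t+1}}|f(x)|$. Now average over $t$.
\end{proof}

\subsection{Thin walls}

Tautness enters through the next lemma, which says that a wall of linear growth has few places to go. Its proof locates many cross-sections of bounded diameter.

\begin{lemma}\label{lem:thin}
Let $M\ge1$ and $\delta>0$. For all large $\ell$ there is a set $\Theta\subseteq\Gamma$ with $|\Theta|\le e^{\delta\ell}$ and the following property. If the ball of radius $\ell$ around an edge $e$ in a minimal wall has at most $M\ell$ elements, then $(e^-)^{-1}\tilde e^-\in\Theta$ for every $\tilde e$ in this ball.
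\end{lemma}

\begin{proof}
Let $\alpha>0$ be small and let $J=\lceil M/\alpha\rceil$.

\emph{Choice of scales.} We define $1=k_1\le\dots\le k_{J+1}$ inductively. Given $k_j$, let $\rho_j=(2k_j+1)M/\alpha$. Let $\mathcal Z_j$ be the finite set of elements of $C^2_c$ with values in $[-3,3]$ that are supported within distance $2\rho_j+2$ of $o$. Choose $K_j$ so that each trivial element of $\mathcal Z_j$ has a primitive in $C^1_c$ of norm at most $K_j$. For nontrivial $\zeta\in\mathcal Z_j$, let
\[
\Omega_n(\zeta)=\{g:\ g\zeta'-\zeta=db\text{ for some }\zeta'\in\mathcal Z_j\text{ and }b\in C^1_c\text{ with }\|b\|_1\le n\}.
\]
If $g\zeta'-\zeta=db$ and $g_0\zeta'-\zeta=db_0$, then $gg_0^{-1}\zeta-\zeta=d(b-gg_0^{-1}b_0)$. Fixing one pair $(g_0,b_0)$ for each $\zeta'$ that occurs, we get $|\Omega_n(\zeta)|\le|\mathcal Z_j|\,|\Lambda_{n+C_j}(\zeta)|$, where $C_j$ does not depend on $n$. By tautness we can choose $n(\zeta)\ge1/\alpha$ with
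\begin{equation}\label{eq:nzeta}
|\mathcal Z_j|\,|\Omega_{n(\zeta)}(\zeta)|\le e^{\alpha n(\zeta)}.
\end{equation}
Let $k_{j+1}$ be an integer larger than $k_j$, than $(2K_j+2)/\alpha$, and than all these $n(\zeta)$. Assume that $\ell\ge k_{J+1}$.

\emph{Cross-sections.} Let $\gamma_0=e,\dots,\gamma_m=\tilde e$ be a geodesic in the wall, and put $x_t=\gamma_t^-$. Let $S_t$ be the sphere of radius $t$ around $e$ in the wall. For an interval $I$, let $D(I)$ be the component of $\bigcup_{t\in I\cap[0,m]}S_t$ that meets $\gamma$. The sets $\Sigma_k(t)=S_t\cap D([t-k,t+k])$ increase with $k$, and $\sum_t|S_t|\le M\ell$. Hence there is $j\le J$ such that $\Sigma_{k_j}(t)=\Sigma_{k_{j+1}}(t)$ for all but $\alpha\ell$ times $t$. By Markov's inequality, we also have $|D([t-k_j,t+k_j])|\le\rho_j$ for all but $\alpha\ell$ times $t$.

Divide $\{0,\dots,m\}$ into at most $3\ell/k_{j+1}$ intervals of at most $k_{j+1}$ times each. Call $t$ \emph{good} if it has both of the properties above and is not the last time of its interval.

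Fix one of the intervals $I$, and write $D_t=D(I)\cap S_t$ and $D_{s,t}=D_{s+1}\cup\dots\cup D_t$. For $t,t+1\in I$, let $z_t$ be the restriction of $db_{D_t}$ to the faces that contain an edge of $S_{t+1}$. We claim that $db_{D_t}=z_t-z_{t-1}$ when $t\pm1\in I$. Both sides vanish on faces with no edge in $D_t$. On any other face, the wall edges are pairwise adjacent, so they all lie in $D_t\cup D_{t+1}$ or all lie in $D_{t-1}\cup D_t$. The claim then follows from $dd\one_V=0$. Thus
\begin{equation}\label{eq:slab}
z_t-z_s=db_{D_{s,t}}\qquad\text{for good }s\le t\text{ in }I.
\end{equation}
If $t$ is good, then $D_t\subseteq\Sigma_{k_{j+1}}(t)=\Sigma_{k_j}(t)$ lies within wall distance $\rho_j$ of $\gamma_t$. Hence $\zeta_t:=x_t^{-1}z_t$ belongs to $\mathcal Z_j$.

If $\zeta_t$ is trivial for one good $t\in I$, then by \eqref{eq:slab} it is trivial for all of them. In that case Lemma~\ref{lem:minimal} gives $t-s\le|D_{s,t}|\le2K_j$ for all good $s\le t$ in $I$, and we declare these at most $2K_j+1$ times not to be good. Altogether, at most $5\alpha\ell$ times are not good, and $\zeta_t$ is nontrivial at every good time.

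\emph{Encoding.} We travel from time $0$ to time $m$ as follows. From a time $s$ that is not good, make a \emph{short move} to $s+1$. From a good time $s$, make a \emph{long move} to the last good time $t\ge s$ in the same interval with $|D_{s,t}|\le n(\zeta_s)$, and follow it by a short move. For a short move we record its displacement, which lies in $B_2(o)$. For a long move we record $\zeta_s$ and its displacement $x_s^{-1}x_t\in\Omega_{n(\zeta_s)}(\zeta_s)$.

If two consecutive long moves start at times $s<s'$ of the same interval, then $|D_{s,s'}|>n(\zeta_s)$. So the sum of $n(\zeta_s)$ over all long moves is at most $M\ell+3\ell\le4M\ell$. There are therefore at most $4M\alpha\ell$ long moves, and at most $13M\alpha\ell$ moves in all.

Give each short record weight $1$, and each long record $(\zeta,g)$ weight $e^{-\alpha n(\zeta)}$. By \eqref{eq:nzeta}, the total weight of all possible records is at most $|B_2(o)|+1$. The product of the weights along our journey is at least $e^{-4M\alpha\ell}$. Hence $x_0^{-1}x_m$ has at most $Je^{4M\alpha\ell}(|B_2(o)|+2)^{13M\alpha\ell}$ possible values. This is at most $e^{\delta\ell}$ if $\alpha$ is small and $\ell$ is large.
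\end{proof}

\subsection{Proof of Proposition~\ref{prop:count}}

We connect the rim by a shortest tree and show that this tree spends most of its length in thin parts of the wall.

\begin{proof}[Proof of Proposition~\ref{prop:count}]
We will choose $M$, then $\ell$, then $\eps$. Let $n\ge1/\eps$, and let $D$ be an $\eps$-patch of size $n$ containing $e_0$. In this proof, distances are measured in the graph $D$. Call $e_0$ and the elements of the rim \emph{terminals}. Let $\tau$ be a subtree of $D$ that contains the terminals and has as few vertices as possible. Its leaves are terminals, so it has at most $4\eps n$ terminals and branch points together. Call a vertex of $\tau$ \emph{regular} if it is at distance greater than $2\ell$ from all of these. At most $C_\ell\eps n$ vertices of $\tau$ are not regular.

If $e$ is regular and $\tilde e\in\tau$ is within distance $2\ell$ of $e$, then their distance in $\tau$ is also at most $2\ell$. Otherwise we could delete the first $2\ell$ vertices after $e$ on the path to $\tilde e$ in $\tau$, and reconnect the two parts using at most $2\ell-1$ vertices. So the ball of radius $2\ell$ around a regular vertex contains at most $5\ell$ vertices of $\tau$.

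The ball of radius $\ell$ around a regular vertex is the same in $D$ as in the whole wall. Call the vertex \emph{thin} if this ball has at most $M\ell$ elements, and \emph{thick} otherwise. A maximal set of thick vertices at mutual distances greater than $2\ell$ has at most $n/(M\ell)$ elements. Hence there are at most $5n/M$ thick vertices.

Follow the contour walk of $\tau$, which starts and ends at $e_0$ and has length less than $2n$. From a thin vertex, advance $\ell$ steps in a single move. From any other vertex, advance one step. No terminal is skipped. There are at most $2n/\ell$ moves of the first kind, and at most
\[
L=\bigl(2/\ell+C/M+C_\ell\eps\bigr)n
\]
moves in all. A move of the first kind has its displacement in the set $\Theta$ of Lemma~\ref{lem:thin}, which we apply with $\delta/4$. The cochain $db_D$ is bounded and is supported within bounded distance of the positions visited. It therefore has at most $|\Theta|^{2n/\ell}C^{L+1}\le e^{\delta n/2}C^{L+1}$ possible values, where $C$ depends only on $X$. Taking $M$ large, then $\ell$ large, then $\eps$ small completes the proof.
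\end{proof}

\section{Taut groups are obstacles to uniqueness}\label{sec:main}

\begin{theorem}\label{thm:taut}
Every taut, finitely presented, nonamenable group is an obstacle to uniqueness.
\end{theorem}

Throughout this section, $\Gamma$ is taut, $G$ is a Cayley graph of a finitely generated group containing $\Gamma$, and $p=p_u(\Gamma;G)$. We suppose for contradiction that $\omega_p$ has a unique $\Gamma$-infinite cluster $K_\infty$. Whenever we take a point $y$ of some set nearest to $x\in\Gamma$, we break ties using a fixed ordering of the elements $x^{-1}y$.

\subsection{A supercritical background}

We first find a smaller parameter at which infinite clusters are hard to avoid. For transitive graphs, estimates of this kind appear in \cite{HH,DERST}. The differential inequality below is the one used by Hermon and Hutchcroft \cite{HH}, and the construction of paths follows \cite{BLS}.

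\begin{lemma}\label{lem:background}
There are $p_0<p$, $c>0$, and a connected subgraph $G_0$ induced by a bounded neighbourhood of $\Gamma$ in $G$, such that the union $I$ of the infinite clusters of $\omega_{p_0}\cap G_0$ satisfies
\[
\P(A\cap I=\emptyset)\le e^{-c|A|}\qquad\text{for every finite set $A$ of vertices of $G_0$.}
\]
\end{lemma}

\begin{proof}
For $x\in\Gamma$, let $\hat x$ be the nearest point of $K_\infty\cap\Gamma$. Call an edge of $X$ from $x$ to $y$ \emph{good} if $\hat x$ and $\hat y$ are joined by a $(p-1/R)$-open path that stays within $G$-distance $R$ of $x$. The probability of this tends to $1$ as $R\to\infty$. Fix $R$ so large that Lemma~\ref{lem:BLS} gives a subgraph $\omega'$ of the good edges, that $p_1=p-1/R$ is positive, and that the $R$-neighbourhood $G_0$ of $\Gamma$ is connected.

Let $T_t(A)$ be the number of edges of $G_0$ from $A$ to a vertex that lies in an infinite $t$-open cluster of $G_0\setminus A$. We claim that $\E T_{p_1}(A)\ge c|A|$.

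Let $A'$ be the set of points of $\Gamma$ within $G$-distance $R$ of $A$, so that $|A'|\ge c|A|$. By Menger's theorem, there are at least $h|A'\cap\omega'|$ edge-disjoint infinite paths of good edges starting in $A'$. Each of them gives a $p_1$-open walk to infinity in $G_0$. These walks start in the $R'$-neighbourhood $A^+$ of $A$ in $G_0$, for a constant $R'$, and each edge is used by boundedly many of them. Considering their last exits from $A^+$ gives $\E T_{p_1}(A^+)\ge c|A|$.

Now let $A_1$ be the $1$-neighbourhood in $G_0$ of any finite set $A_0$. An edge counted by $T_{p_1}(A_1)$ is $p_1$-open with conditional probability $p_1$. If it is open, then its endpoint in $A_1$ is the outer endpoint of an edge counted by $T_{p_1}(A_0)$. So $\E T_{p_1}(A_0)\ge c\,\E T_{p_1}(A_1)$, and $R'$ applications of this prove the claim.

Let $u(t)$ be the probability that the union of the clusters of $A$ in $\omega_t\cap G_0$ is finite. Condition on this union being a given finite set $A''\supseteq A$. Then $T_t(A'')$ has its unconditioned law, and the edges it counts are $(t+s)$-open independently with probability at least $s$. If one of them is $(t+s)$-open, then $A$ is connected to infinity. By Fatou's lemma, the increasing function $-\log u$ has lower right Dini derivative at least $c|A|$ on $[p_1,p)$. Any $p_0\in(p_1,p)$ therefore works.
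\end{proof}

We fix $p_0$, $G_0$ and $I$ from now on, and record three consequences. First, $\P(A\cap I=\emptyset)=\E(1-p_0)^{T_{p_0}(A)}$. By Jensen's inequality, for each $\lambda\in(0,1)$ there is $c_\lambda>0$ with
\begin{equation}\label{eq:touch}
\E\,\lambda^{T_{p_0}(A)}\le e^{-c_\lambda|A|}.
\end{equation}
Second, let $O_r=\{x\in\Gamma:B_r(x)\cap I=\emptyset\}$ be the set of \textbf{holes}. Nonamenability gives $|N_r(A)|\ge(1+c)^r|A|$, so there are $\eps_r\to0$ with
\begin{equation}\label{eq:holes}
\P(A\subseteq O_r)\le\eps_r^{|A|}\qquad\text{for every finite }A\subseteq\Gamma.
\end{equation}
Third, $I\subseteq K_\infty$ almost surely. Indeed, an infinite cluster of $\omega_{p_0}\cap G_0$ is joined to $\Gamma$ by infinitely many disjoint paths of bounded length, and infinitely many of these are $p$-open.

\subsection{Tightening the walls}

Let $q\in[(p_0+p)/2,p)$. Constants will not depend on $q$. A \textbf{labelling} is an FIID map $\Phi$ from $\Gamma$ to finite sets of clusters of $\omega_q$. The \textbf{territory} of a cluster $K$ is $V_K=\{x:K\in\Phi(x)\}$. Put
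\[
\Per(\Phi)=\sum_{s\in S}\E|\Phi(o)\sd\Phi(s)|,\qquad\dist(\Phi,\Phi')=\E|\Phi(o)\sd\Phi'(o)|.
\]
Let $\pi(x)$ be the point of $I\cap\Gamma$ nearest to $x$, and define the natural labelling $\Phi_0(x)=\{K_q(\pi(x))\}$. Since $I\subseteq K_\infty$, any two points of $I$ are almost surely connected in $\omega_q$ for some $q<p$. Hence $\eta_0:=\Per(\Phi_0)$ tends to $0$ as $q\uparrow p$.

\begin{lemma}\label{lem:tighten}
For $q$ close to $p$ there is a labelling $\Phi$ whose territories are pairwise disjoint and minimal, such that $\eta:=\Per(\Phi)$ satisfies $0<\eta\le\eta_0$, and $\dist(\Phi,\Phi_0)\le3\eta_0/\iota$.
\end{lemma}

\begin{proof}
Assume that $3\eta_0/\iota\le1/8$. Call a labelling $\Phi$ \emph{admissible} if $\dist(\Phi,\Phi_0)\le1/2$, and let $\eta\le\eta_0$ be the infimum of $\Per$ over admissible labellings. Applying \eqref{eq:gap} to the superlevel sets of $x\mapsto|\Phi(x)\sd\Phi_0(x)|$ shows that every admissible $\Phi$ satisfies
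\[
\iota\dist(\Phi,\Phi_0)\le\Per(\Phi)+\eta_0.
\]
So if $\Phi$ and $\Phi'$ are admissible with perimeters at most $2\eta_0$, then both are within $1/8$ of $\Phi_0$, and their pointwise union and intersection are admissible. Submodularity of the perimeter then gives $\Per(\Phi\cap\Phi')\le\Per(\Phi)+\Per(\Phi')-\eta$.

Choose admissible labellings $\Phi_j$, $j\ge1$, with $\Per(\Phi_j)\le\eta+2^{-j}\eta_0$. By induction, $\bigcap_{j=n}^m\Phi_j$ is admissible with perimeter at most $\eta+2^{1-n}\eta_0$. By Fatou's lemma, $\Phi=\liminf_j\Phi_j$ is admissible with perimeter $\eta$. Replace $\Phi(x)$ by $\emptyset$ whenever $|\Phi(x)|\ge2$. This operation does not increase the size of any symmetric difference and fixes singletons. It therefore gives an admissible minimizer with disjoint territories.

Suppose that some territory is not minimal. Then for some $r$, the set of $x$ such that a territory can be improved inside $B_r(x)$ has positive density. Choose an FIID subset of it with very small positive density and mutual distances greater than $2r+2$, and make one improvement at each of its points. The resulting labelling is admissible and has smaller perimeter, a contradiction.

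Finally, suppose that $\eta=0$. Then $\Phi(x)$ does not depend on $x$. It is a singleton with positive probability, and hence almost surely by ergodicity. Lemma~\ref{lem:HP} then gives a unique $\Gamma$-infinite cluster at $q<p_u(\Gamma;G)$, which is impossible.
\end{proof}

Let $W$ be the disjoint union of the walls $\partial V_K$ of $\Phi$. We identify $e\in\partial V_K$ with the half of $e$ that lies in $V_K$. This makes $W$ an FIID subgraph of a fixed graph as in Proposition~\ref{prop:cut}. It has density $\eta$, and its components are infinite by Lemma~\ref{lem:minimal}.

\subsection{The tightened walls stay close to the clusters}

So far $\eta$ could be much smaller than $\eta_0$, and $W$ could have little to do with the percolation near it. The next lemma rules this out.

\begin{lemma}\label{lem:stable}
For $q$ close to $p$ we have $\dist(\Phi,\Phi_0)\le C\eta$.
\end{lemma}

\begin{proof}
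Fix an equivariant map $v\mapsto\bar v$ from the vertices of $G_0$ to $\Gamma$ that is the identity on $\Gamma$. Let $\widehat W$ be the $\rho$-neighbourhood in $G_0$ of the set of endpoints of edges of $W$. We take the constant $\rho$ so large that all components of $\widehat W$ in $G_0$ are infinite, and that $\Phi(\bar u)=\Phi(\bar v)$ for every edge $uv$ of $G_0$ with $u\notin\widehat W$. Let
\[
U=\{v\in I:\Phi(\bar v)\ne\{K_q(v)\}\},\qquad Z=U\cup\widehat W.
\]
By the choice of $\rho$,
\begin{equation}\label{eq:U}
\text{if $u\in U\setminus\widehat W$, $v\in I$ and $uv$ is a $q$-open edge of $G_0$, then $v\in U$.}
\end{equation}
An infinite $p_0$-open path starting in $U$ therefore stays in $U$ until it meets $\widehat W$. So the subgraph of $G_0$ induced by $Z$ has only infinite components. Also $\dens(Z)>0$, and $\dens(Z)\to0$ as $q\uparrow p$ by Lemma~\ref{lem:tighten} and the inclusion $I\subseteq K_\infty$.

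\emph{Step 1: $\dens(Z)\le C\eta$.} Let $\eps>0$ be a small constant. Since $\dens(\widehat W)\le C\eta$, it suffices to show that $\dens(\widehat W)>\eps\dens(Z)$ for $q$ close to $p$. Suppose not, and partition $Z$ as in Proposition~\ref{prop:cut}(2). For a piece $P$, let $P'$ be the set of its vertices that lie in $\widehat W$ or in the rim. The pieces with $|P'|\le4\eps|P|$ cover at least half the density of $Z$.

Consider such a piece, of size $n$. By \eqref{eq:U}, every $p_0$-open edge leaving $P$ starts in $P'$, and so does every $q$-open edge from $P$ to $I\setminus P$. Since $P\setminus P'\subseteq I$, every $p_0$-open component of $P$ meets $P'$. With $\Delta$ the degree of $G$ and $\eps'=4(\Delta+1)\eps$, we conclude that:
\begin{enumerate}
\item[(a)] $P$ can be made into a cluster of $\omega_{p_0}\cap G_0$ by changing the states of at most $\eps'n$ edges that touch $P$;
\item[(b)] at most $\eps'n$ of the edges counted by $T_{p_0}(P)$ are $q$-open.
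\end{enumerate}

In any configuration, at most $\sum_{j\le\eps'n}\binom{\Delta n}{j}$ sets of size $n$ containing a given vertex satisfy (a). Indeed, each is found by exploring the cluster of that vertex with a fixed rule and reversing at most $\eps'n$ of the first $\Delta n$ answers. For a fixed set $P$, the event (a) depends only on the $p_0$-states of the edges touching $P$, and so is independent of $T_{p_0}(P)$. Given $\omega_{p_0}$, edges are $q$-open independently with probability at least $(p-p_0)/2$. Exponential Markov and \eqref{eq:touch}, with $\lambda=1-(p-p_0)/4$, show that (b) has conditional probability at most $e^{\eps'n-c_\lambda n}$ given (a).

If $\eps$ is small enough, a given vertex therefore lies in a set of size $n$ satisfying (a) and (b) with probability at most $e^{-cn}$. Thus $\dens(Z)\le C\sum_{n\ge N}e^{-cn}$ for every $N$, a contradiction.

\emph{Step 2: holes.} Let $\bar Z$ be the image of $Z$ in $\Gamma$, and let $Y_0=N_r(\bar Z)$ for a large constant $r$. The components of $Y_0$ in $X$ are infinite. Let $Y$ be the union of the components of $Y_0\cup O_r$ that meet $Y_0$. By \eqref{eq:holes}, the probability that $o$ lies in a connected set of size $n$ at least half of which is in $O_r$ is at most $C^n\eps_r^{n/2}\le2^{-n}$. Partitioning $Y$ by Proposition~\ref{prop:cut}(1) and letting $N\to\infty$ gives $\dens(Y\cap O_r)\le\dens(Y)/2$. Hence $\dens(Y)\le2\dens(Y_0)\le C\eta$.

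It remains to check that $\Phi(x)\ne\Phi_0(x)$ implies $x\in Y$. A geodesic from $x$ to $\pi(x)$ meets $\bar Z$, because either it crosses a wall or $\pi(x)\in U$. Before it first enters $Y_0$, it is at distance greater than $r$ from $\pi(x)$, and hence from $I\cap\Gamma$. So it reaches $Y_0$ through $O_r$, as required.
\end{proof}

Let $W_0$ be the set of endpoints of the edges of $X$ along which $\Phi_0$ changes.

\begin{lemma}\label{lem:near}
For $q$ close to $p$ and every $r\ge1$, the part of $W$ at distance at least $r$ from $W_0$ has density at most $C\eta/r$.
\end{lemma}

\begin{proof}
For $1\le t\le r$, let $A_t$ be the set of vertices at distance at least $t$ from $W_0$. The labelling equal to $\Phi_0$ on $A_t$ and to $\Phi$ elsewhere is admissible, so its perimeter is at least $\eta$. It has no walls inside $A_t$. The part of $W$ inside $A_t$ therefore has density at most $C\,\E[|\Phi(o)\sd\Phi_0(o)|;\,o\in A_t\setminus A_{t+1}]$. Average over $t$ and apply Lemma~\ref{lem:stable}.
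\end{proof}

\subsection{The Peierls estimate}

\begin{lemma}\label{lem:ld}
For every $r$ there is $\kappa>0$ such that the following holds for all $q$ close to $p$. For every finite set $A$ of edges of $X$, the probability that at least half of $A$ lies within distance $r$ of $W_0$ is at most $2e^{-\kappa|A|}$.
\end{lemma}

\begin{proof}
By \eqref{eq:holes}, we can fix $r'$ such that the probability that at least a quarter of the edges $e\in A$ have $e^-\in O_{r'}$ is at most $2^{|A|}\eps_{r'}^{|A|/(4|S|)}\le e^{-|A|}$.

Let $\mathscr A_L(x)$ be the event that there are two points of $B_{r'+2r+4}(x)$ whose clusters in $\omega_{p_0}\cap G_0$ have at least $L$ vertices, and which are not joined in $G$ by a $(p-1/L)$-open path of length at most $L$. Since $I\subseteq K_\infty$, we can fix $L$ with $\P(\mathscr A_L(o))\le1/8$. The events $\mathscr A_L(e^-)$ have a dependency graph of bounded degree, so they split into boundedly many independent families. By the inequalities of H\"older and Hoeffding, the probability that $\mathscr A_L(e^-)$ holds for at least a quarter of the edges $e\in A$ is at most $e^{-\kappa|A|}$, for some $\kappa\in(0,1)$.

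Suppose that $q\ge p-1/L$ and that $e$ is within distance $r$ of $W_0$. Then $\Phi_0$ is not constant on $B_{r+2}(e^-)$. If $e^-\notin O_{r'}$, then $\pi$ maps this ball into $B_{r'+2r+4}(e^-)$, and so $\mathscr A_L(e^-)$ holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:taut}]
We choose the constants in the following order.
\begin{itemize}
\item Choose $r_1$ so that the bound $Cn/r_1$ in Lemma~\ref{lem:minimal}(2) is at most $n/4$. Let $m$ be the largest number of edges within distance $r_1$ of a given edge.
\item Choose $r_2$ so that the bound $C\eta/r_2$ in Lemma~\ref{lem:near} is at most $\eta/(16m)$. Call an edge \emph{far} if it is at distance at least $r_2$ from $W_0$.
\item Take $\kappa$ from Lemma~\ref{lem:ld} with $r=r_1+r_2+1$, and take $\eps$ from Proposition~\ref{prop:count} with $\delta=\kappa/2$.
\item Fix $q$ so close to $p$ that all the lemmas above apply, and that Proposition~\ref{prop:cut}(2) applies to $W$ with $\eps/4$.
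\end{itemize}

For each $N$, partition $W$ into pieces of size at least $N$ with rim of density at most $\eps\eta/4$. Call a piece $D$ \emph{typical} if it is an $\eps$-patch and has at most $|D|/(4m)$ far edges. Typical pieces have total density at least $\eta/2$.

Fix an edge $e_0$ and a large $n$. For each of the at most $e^{\kappa n/2}$ cochains in Proposition~\ref{prop:count}, fix one $\eps$-patch $D^*$ of size $n$ that produces it. These patches are deterministic. Suppose that $e_0$ lies in a typical piece $D$ of size $n$, and let $D^*$ be the chosen patch with $db_{D^*}=db_D$. At least $3n/4$ edges of $D^*$ are within distance $r_1$ of $D$, and at most $n/4$ are within distance $r_1$ of a far edge of $D$. So at least half of $D^*$ is within distance $r$ of $W_0$. Each edge lies in at most two walls, so Lemma~\ref{lem:ld} and a union bound give
\[
\frac\eta2\le2|S|\sum_{n\ge N}e^{\kappa n/2}\cdot2e^{-\kappa n}.
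\]
Letting $N\to\infty$ gives $\eta=0$, contradicting Lemma~\ref{lem:tighten}.
\end{proof}

\section{Two criteria for tautness}\label{sec:taut}

\subsection{Vanishing of the first $\ell^2$-Betti number}

For a nonamenable group, $\beta_1^{(2)}(\Gamma)=0$ means that every function $f:\Gamma\to\R$ with $df\in\ell^2$ is the sum of a constant and an element of $\ell^2(\Gamma)$; see \cite{BV} or \cite[Chapters 9 and 10]{LP}. The circle-valued function in the next proof is modelled on the angular coordinate in the square tilings of Benjamini and Schramm \cite{BSsq}.

\begin{prop}\label{prop:betti}
If $\beta_1^{(2)}(\Gamma)=0$, then $\Gamma$ is taut.
\end{prop}

\begin{proof}
Applying the hypothesis to indicators of sets with finite boundary shows that $\Gamma$ is one-ended. Suppose that $z\in C^2_c$ satisfies $|\Lambda_n(z)|\ge e^{cn}$ for all $n\ge n_0$. We must show that $z$ is trivial.

Let $\mu_n$ be the uniform measure on a finite subset of $\Lambda_n(z)$ with at least $e^{cn}$ elements. Then $\mu_nz-z=db_n$ for a real cochain $b_n$ with $\|b_n\|_1\le n$. Put $\nu_n=\mu_{n_0}*\dots*\mu_n$, so that $\|\nu_n\|_2\le e^{-cn/2}$. Since $\Gamma$ acts freely on cells,
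\[
\nu_{n+1}z-\nu_nz=d(\nu_nb_{n+1}),\qquad\|\nu_nb_{n+1}\|_2\le(n+1)e^{-cn/2},\qquad\|\nu_nz\|_2\to0.
\]
Summing over $n$ gives $z=db$ for a real cochain $b\in\ell^2$.

As $z$ is integer-valued, the reduction of $b$ modulo $\Z$ has coboundary zero. It therefore equals $d\theta$ for some $\theta:\Gamma\to\R/\Z$. The function $e^{2\pi i\theta}$ has its gradient in $\ell^2$, so it differs from a constant by an element of $\ell^2$. Hence, after adding a constant to $\theta$, we can lift $\theta$ to a real function $\tilde\theta\in\ell^2(\Gamma)$. The cochain $b-d\tilde\theta$ is integer-valued and square-summable, so it is finitely supported. Its coboundary is $z$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:cayley} and~\ref{thm:betti}]
Theorem~\ref{thm:betti} follows from Theorem~\ref{thm:taut} and Proposition~\ref{prop:betti}. In particular, no Cayley graph of $\Gamma$ has a unique infinite cluster at $p_u$. The number of infinite clusters at $p_u$ is thus $0$ or $\infty$ \cite{NS}. To exclude $0$ we make one exception to the policy stated in the introduction, and use the theorem that $p_c<p_u$ on every nonamenable Cayley graph \cite{OAIpu}. Nothing else in the paper depends on this.
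\end{proof}

\subsection{Groups without hanging surfaces}

\begin{prop}\label{prop:nohanging}
If $\Gamma$ is torsion-free and one-ended and has no hanging surface, then $\Gamma$ is taut.
\end{prop}

Let $g\in\Gamma$ have infinite order. A component of $X\setminus N_r(\langle g\rangle)$ is \textbf{deep} if it is not contained in any bounded neighbourhood of $\langle g\rangle$. We say that $g$ \textbf{separates} if there are at least two deep components for some $r$. We use the following theorem, which originates in work of Dunwoody and Swenson \cite{DS} and Bowditch \cite{Bow}.

\begin{theorem}[{\cite[Chapter 7]{SS}}]\label{thm:SS}
Let $\Gamma$ be torsion-free, finitely presented, nonamenable and one-ended. Suppose that $g$ and $g'$ both separate and that $\langle g\rangle\cap\langle g'\rangle$ is trivial. Suppose also that, for some $r$ and all large $k$, the points $g'^{\,k}$ and $g'^{\,-k}$ lie in different components of $X\setminus N_r(\langle g\rangle)$. Then $\Gamma$ has a hanging surface.
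\end{theorem}

Here is the translation into the language of \cite{SS}. By one-endedness, a deep component is invariant under a nontrivial power of $g$, so it is a nontrivial almost invariant set over a two-ended subgroup. The hypothesis says that two such sets cross strongly. The conclusion in \cite{SS} is that their regular neighbourhood has a vertex of finite-by-Fuchsian type. In a torsion-free nonamenable group, such a vertex is a hanging surface.

For the rest of this subsection, $\Gamma$ is torsion-free and one-ended, and $z\in C^2_c$ is nontrivial. Let $H=\bigcup_n\Lambda_n(z)$, which is a subgroup. For $g\in H\setminus\{o\}$, choose any $b_g\in C^1_c$ with $db_g=gz-z$. The cochain $\sum_{k\in\Z}g^kb_g$ has coboundary zero, so it equals $df_g$ for some $f_g:\Gamma\to\Z$.

\begin{lemma}\label{lem:sides}
Every $g\in H\setminus\{o\}$ separates. Moreover, for each $M$ there is a finite connected subgraph $J$ of $X$ with the following property. If $f\in C^0_c$ and $df=df_g$ on $g^kJ$ for each $k$ in a finite set $\mathcal K$, then $f$ is nonzero at $M|\mathcal K|$ or more vertices of $\bigcup_{k\in\mathcal K}g^kJ$.
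\end{lemma}

\begin{proof}
Choose $r$ so that $N_r(\langle g\rangle)$ contains the support of $df_g$. Then $f_g$ is constant on each complementary component, and these components fall into finitely many $\langle g\rangle$-orbits.

Suppose that $f_g$ takes the same value, say $0$, on all deep components. Then it is supported in a bounded neighbourhood of $\langle g\rangle$, which we write as a disjoint union $\bigcup_{k\in\Z}g^kA$ with $A$ finite. Let $f^+$ be the restriction of $f_g$ to $\bigcup_{k\ge0}g^kA$. The cochain $df^+-\sum_{k\ge0}g^kb_g$ is finitely supported and has coboundary $z$, a contradiction.

So $f_g$ takes different values on two deep components. Choose sets $Y$ and $Y'$ of $M$ vertices in these components, with all $2M$ vertices in different $\langle g\rangle$-orbits, and let $J$ contain $Y\cup Y'$. If $df=df_g$ on $g^kJ$, then $f$ vanishes nowhere on $g^kY$ or nowhere on $g^kY'$.
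\end{proof}

\begin{lemma}\label{lem:dichotomy}
Either $|\Lambda_n(z)|=O(n)$, or there are $a_1,a_2\in H\setminus\{o\}$ such that $\langle a_1\rangle\cap\langle a_2\rangle$ is trivial.
\end{lemma}

\begin{proof}
We may assume that $H$ is nontrivial. Let $g\in H\setminus\{o\}$, put $b^{(k)}=\sum_{j=0}^{k-1}g^jb_g$, and take $J$ from Lemma~\ref{lem:sides} with $M\ge3\|b_g\|_1/\iota$.

Suppose that $k>0$ and that $g^kz-z=db$ with $\|b\|_1\le n$. Then $b^{(k)}-b=df$ with $f\in C^0_c$, and $df=df_g$ on $g^jJ$ for all but $O(n)$ values $j\in[0,k)$. Hence $\iota M(k-O(n))\le k\|b_g\|_1+n$, which gives $k=O(n)$. Since $\Lambda_n(z)$ is symmetric, the first alternative holds if $H$ is cyclic.

Next suppose that $t\in H\setminus\{o\}$ commutes with $g$. Then $b^{(k)}-tb^{(k)}+g^kb_t-b_t$ has coboundary zero. It therefore equals $df$, with $\iota\|f\|_1\le2k\|b_g\|_1+2\|b_t\|_1$. If $t$ is far enough from $\langle g\rangle$, then the support of $tb^{(k)}$ misses every $g^jJ$. In that case $\|f\|_1\ge M(k-O(1))$, which is a contradiction for large $k$. So $\langle g\rangle$ has finite index in its centralizer in $H$. Being torsion-free, this centralizer is cyclic.

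The same applies to $g^m$ for $m\neq0$. The centralizer of $g^m$ in $H$ is cyclic and contains $g$, so it equals that of $g$. If the second alternative fails, then every element of $H$ commutes with some $g^m$, $m\neq0$, and so $H$ is cyclic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nohanging}]
Suppose that the second alternative of Lemma~\ref{lem:dichotomy} holds for some nontrivial $z$. We will verify the hypothesis of Theorem~\ref{thm:SS}.

Consider reduced words in the four letters $a_1^{\pm1},a_2^{\pm1}$, and call their maximal constant subwords \emph{syllables}. Since $\langle a_1\rangle\cap\langle a_2\rangle$ is trivial,
\begin{equation}\label{eq:two}
\text{a word with at most two syllables that represents an element of $B_r(o)$ has length at most $C_r$,}
\end{equation}
and no nonempty such word represents $o$. Choose the cochains so that $b_{\alpha^{-1}}=-\alpha^{-1}b_\alpha$ for each letter $\alpha$. For a word $w=\alpha_1\cdots\alpha_\ell$ with prefixes $x_0,\dots,x_\ell\in\Gamma$, put $b_w=\sum_jx_{j-1}b_{\alpha_j}$. Then $db_w=x_\ell z-z$.

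\emph{Step 1: words with long syllables do not come back.} We claim that for each $r$ and all large $n$, no word with at least three syllables, all of length at least $n$ except perhaps the first and last, represents an element of $B_r(o)$.

Let $B=\max_\alpha\|b_\alpha\|_1$. For each letter $\alpha$, take $J_\alpha$ from Lemma~\ref{lem:sides} with $M\ge4B/\iota$. We may assume that every $J_\alpha$ and the support of every $b_\alpha$ lie in $B_{r/2}(o)$. Let $w$ be a shortest counterexample, with length $\ell$ and $m$ syllables, so that $\ell\ge nm/3$. Since $x_\ell\in H\cap B_r(o)$, we have $b_w-b=df$, where $f\in C^0_c$ and $b$ belongs to a finite list depending only on $r$.

By minimality and \eqref{eq:two}, if $0\le i<j\le\ell$, $(i,j)\ne(0,\ell)$, and $x_i$ is within distance $r$ of $x_j$, then $j-i\le C_r$ and $x_i\neq x_j$. Discard the indices within $C_r+1$ of an end of a syllable, and those for which $B_r(x_j)$ meets the support of $b$. This discards at most $C'm$ indices, where $C'$ does not depend on $n$. For a remaining index $j$ in a syllable with letter $\alpha$, we have $df=x_j\,df_\alpha$ on $x_jJ_\alpha$. These subgraphs are disjoint for different syllables. Applying Lemma~\ref{lem:sides} to each syllable gives
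\[
4B(\ell-C'm)\le\iota\|f\|_1\le B\ell+\|b\|_1,
\]
which is false for large $n$. This proves the claim. In particular, $a_1^n$ and $a_2^n$ freely generate a free group for large $n$.

\emph{Step 2: some pairing of the four rays crosses.} For each letter $\alpha$, let $b_\alpha^+=\sum_{k\ge0}\alpha^kb_\alpha$. These four cochains all have coboundary $-z$. So there are functions $\theta_\alpha:\Gamma\to\Z$ with $d\theta_\alpha-d\theta_\beta=b^+_\alpha-b^+_\beta$ for all letters $\alpha,\beta$.

Choose $r_0$ so that $B_{r_0}(o)$ contains the four letters and the supports of the $b_\alpha$. By \eqref{eq:two}, for large $k_0$ the connected set $\bigcup_{k\ge k_0}B_{r_0}(\alpha^k)$ avoids the support of $b^+_\beta$ for each $\beta\ne\alpha$. So for $\beta,\gamma\ne\alpha$, the function $\theta_\beta-\theta_\gamma$ has a constant value $\theta_{\beta\gamma}(\alpha)$ on this set. We claim that, for some ordering $\alpha,\beta,\gamma,\delta$ of the four letters,
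\begin{equation}\label{eq:cross}
\theta_{\beta\gamma}(\alpha)\ne\theta_{\beta\gamma}(\delta).
\end{equation}

Suppose not, and write $\theta_{\beta\gamma}$ for the common value. Evaluating on the fourth ray shows that $\theta_{\alpha\beta}+\theta_{\beta\gamma}=\theta_{\alpha\gamma}$. After adding constants to the functions $\theta_\alpha$, we may therefore assume that all these values vanish. Then, far along each ray, the three functions belonging to the other rays agree. Let $\theta(x)$ be the second smallest of the four values $\theta_\alpha(x)$. Far along each ray, $\theta$ equals the three functions that agree. Along an edge outside all four supports, the four functions and $\theta$ change by the same amount. So $d(\theta_{a_1}-\theta)=b^+_{a_1}$ on all but finitely many edges. This makes $z$ trivial, a contradiction.

\emph{Step 3: periodic lines that cross.} Take an ordering satisfying \eqref{eq:cross}, and for large $n$ let $g=\beta^n\gamma^{-n}$ and $g'=\delta^n\alpha^{-n}$. Both words are cyclically reduced, and we use the first of them to define $b_g$. Nontrivial powers of $g$ begin with $\beta$ or $\gamma$, and those of $g'$ begin with $\delta$ or $\alpha$. By Step 1, the subgroups $\langle g\rangle$ and $\langle g'\rangle$ are infinite and intersect trivially. Both elements separate, by Lemma~\ref{lem:sides}.

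Call the set of prefixes of the positive and negative powers of a word its \emph{axis}. Let $k\ge1$, and sum $df_g$ along the path from $g'^{\,-k}$ to $g'^{\,k}$ that joins consecutive points of the axis of $g'$ by geodesics. A nonzero contribution requires a point $x$ on the axis of $g$ within distance $2r_0$ of a point $y$ on the axis of $g'$. The word leading from $x$ through $o$ to $y$ is reduced, and its inner syllables have length at least $n$. By Step 1 and \eqref{eq:two}, its length is at most $C_{2r_0}$. For large $n$, the contributions are therefore exactly those obtained by summing $b^+_\beta-b^+_\gamma$ from far along the ray of $\alpha$ to far along the ray of $\delta$. Thus
\[
f_g(g'^{\,k})-f_g(g'^{\,-k})=\theta_{\beta\gamma}(\delta)-\theta_{\beta\gamma}(\alpha)\ne0.
\]
The function $f_g$ is constant on each component of the complement of a suitable neighbourhood of $\langle g\rangle$, and $g'^{\,\pm k}$ lie outside this neighbourhood for large $k$. Theorem~\ref{thm:SS} now gives a hanging surface.

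So if $\Gamma$ has no hanging surface, then $|\Lambda_n(z)|=O(n)$ for every nontrivial $z$, and $\Gamma$ is taut.
\end{proof}

\section{Hanging surfaces and a conjecture of Benjamini and Schramm}\label{sec:hanging}

\begin{theorem}\label{thm:hanging}
A finitely generated group with a hanging surface is not an obstacle to uniqueness.
\end{theorem}

If the surface $\Sigma$ is closed, then the group has a one-ended, nonamenable, planar Cayley graph, and the theorem follows from \cite{BS01}. From now on $\Gamma$ is a finitely generated group with a hanging surface $\Sigma$ that has nonempty boundary, and $Q=\pi_1(\Sigma)$.

\subsection{The ambient graph}

For each component of $\partial\Sigma$, attach to the vertex $Q$ a new vertex and edge carrying the corresponding boundary subgroup, and slide the old edges at $Q$ to these new vertices. Then collapse all edges not incident to $Q$. We obtain a graph of groups for $\Gamma$ with one edge for each component of $\partial\Sigma$, joining $Q$ to one of the other vertex groups $A_1,\dots,A_m$. These groups are finitely generated, because $\Gamma$ and the edge groups are.

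Let $k$ be a large integer and let $\mathbb F_k$ be the free group of rank $k$. Constants in this section do not depend on $k$. Replacing each $A_i$ by $A_i'=A_i\times\mathbb F_k\times\Z^3$ gives a group $\Gamma'\supseteq\Gamma$. In its Bass--Serre tree, call the cosets of $Q$ \textbf{blocks} and the cosets of the $A_i'$ \textbf{regions}.

We define a graph $\GG$ with vertex set $\Gamma'\times\{1,\dots,m\}$, regarding $(g,i)$ as a point of the region $gA_i'$. Its \textbf{strong edges} make each region into the Cayley graph of $A_i'$, with respect to a fixed generating set of $A_i$ and the standard generators of the other two factors.

To define the remaining edges, cut $\Sigma$ into hexagons along finitely many disjoint arcs. Each block carries a copy of the universal cover of $\Sigma$, whose boundary components correspond to the adjacent regions. For each lifted arc, add a \textbf{weak edge} between the two regions that it joins, choosing the endpoints $\Gamma'$-equivariantly. The graph $\GG$ is connected. Each vertex meets at most $w$ weak edges, where $w$ depends only on $\Sigma$, and has degree at most $Ck$.

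The lifted hexagons are the vertices of a forest $T$, which consists of one $3$-regular planar tree for each block. We identify the edges of $T$ with the weak edges. To keep the two graphs apart, we speak of the \emph{ends} of a weak edge in $T$ and its \emph{endpoints} in $\GG$. For a block $P$ and an adjacent region $R$, the weak edges of $P$ with an endpoint in $R$ form a bi-infinite path in $T$, which we call the \textbf{line} $(P,R)$. Each edge of $T$ lies on two lines. Two lines through a common vertex share exactly one edge.

If $V$ is a union of regions, then its edge boundary $\partial V$ in $\GG$ has even degree at every vertex of $T$. Conversely, every bi-infinite path in $T$ is the boundary of a union of regions: it divides the regions adjacent to its block into two classes, and we extend this division along the Bass--Serre tree.

If $m=1$, then $G=\GG$ is a Cayley graph of $\Gamma'$. In general, let $t_1=o$ and form the free product of $\Gamma'$ with the free group on $t_2,\dots,t_m$. Let $G$ be its Cayley graph with one generator $t_i^{-1}st_j$ for each edge of $\GG$ from $(o,i)$ to $(s,j)$. The map $(g,i)\mapsto gt_i$ embeds $\GG$ in $G$, and $G$ is a tree of translates of $\GG$ glued at cut vertices. So two vertices of $\GG$ are connected in $G$ if and only if they are connected in $\GG$. We will prove that there is a unique $\Gamma$-infinite cluster at $p=p_u(\Gamma;G)$.

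For $t>p_c(\Z^3)$, the $t$-open strong edges of each region $R$ have a unique infinite cluster $K_R$. Indeed, the infinite clusters of neighbouring $\Z^3$-fibres are almost surely joined, so Lemma~\ref{lem:HP} applies. Let $\Fin$ be the set of vertices of $\GG$ that lie in no $K_R$. A finite set $F$ of vertices has at least $(2k-2)|F|$ strong boundary edges, so
\begin{equation}\label{eq:droplet}
\P(\text{the strong boundary of $F$ is closed})\le\eps^{|F|},\qquad\text{where }\eps=2^{2-2k}\text{ and }t\ge1/2.
\end{equation}
Given a finite set $A$, there are at most $(Ck)^n$ sets $F\supseteq A$ of size $n$ all of whose components meet $A$. So for $t\ge1/2$ and large $k$, the components of $\Fin$ in $\GG$ are almost surely finite, and $\P(A\subseteq\Fin)\le(Ck\eps)^{|A|}$.

\subsection{Barriers}

A \textbf{barrier} is a pair $(L,F)$, where $L$ is a set of weak edges and $F$ is a set of vertices of $\GG$, such that every edge of $L\sd\partial F$ is closed. Its \textbf{sources} are the vertices of $T$ with odd degree in $L$. Symmetric differences and pointwise limits of barriers are barriers.

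In a barrier, each $K_R$ is either contained in $F$ or disjoint from it. Let $V$ be the union of the regions of the first kind. Passing to $(L\sd\partial V,F\sd V)$ changes neither $L\sd\partial F$ nor the sources, and makes the barrier \textbf{reduced}, meaning that $F\subseteq\Fin$.

For vertices $u\neq v$ of $T$, write $u\sim_tv$ if $\omega_t$ has a finite barrier whose sources are $u$ and $v$, and let $u\sim_tu$. This is an equivalence relation, and each class lies in one tree of $T$. A \textbf{branch} at $u$ is one of the three components obtained by deleting $u$ from its tree. The non-backtracking walk on the finite $3$-regular graph $\Gamma'\backslash T$ is irreducible. Hence
\begin{equation}\label{eq:branch}
\text{each branch at $u$ contains a translate of every branch, based within distance $C$ of $u$.}
\end{equation}

\begin{lemma}\label{lem:basic}
Let $k$ be large.
\begin{enumerate}
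\item For $p_c(\Z^3)<t<1$, there is a unique $\Gamma$-infinite cluster if and only if all the $K_R$ are almost surely connected to each other.
\item If the $K_R$ are not all connected, then there is a reduced barrier with no sources and $L\ne\emptyset$.
\item We have $1/2\le p\le9/10$.
\item For $p<t<1$, all classes of $\sim_t$ are almost surely finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If all the $K_R$ lie in one cluster, apply Lemma~\ref{lem:HP} to that cluster. Conversely, suppose that $K$ is the unique $\Gamma$-infinite cluster. A region $R$ adjacent to the block $Q$ is preserved by an infinite cyclic subgroup $H$ of $Q\subseteq\Gamma$. By Lemma~\ref{lem:HP}, both $K$ and the cluster containing $K_R$ are the unique $H$-infinite cluster. So all the $K_R$ around this block are connected, and by invariance the same holds around every block.

(2) Let $K$ be the cluster in $\GG$ of some $K_R$, and let $V$ be the union of the regions $R'$ with $K_{R'}\subseteq K$. Take $(L,F)=(\partial V,V\sd K)$.

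(3) For $p_c(\Z^3)<t<1/2$, the closed weak edges contain a bi-infinite path of $T$, which separates some of the $K_R$ from each other. So $p\ge1/2$ by (1) and Lemma~\ref{lem:HP}. Now let $t=9/10$. A barrier as in (2) contains an infinite path of $T$ each of whose edges is closed or has an endpoint in $\Fin$. A given path of length $n$ has this property with probability at most $(1/10+2(Ck\eps)^{1/w})^n\le3^{-n}$. So there is almost surely no such barrier.

(4) Suppose that some class is infinite with positive probability. If the path of $T$ from $u$ to $u'$ is closed, then $u\sim_tu'$. By \eqref{eq:branch} and the Harris inequality, with positive probability the class of some $u$ has infinite intersection with two branches at $u$. This gives finite barriers $(L_n,F_n)$ in which $L_n$ is a path through $u$ whose two ends tend to infinity. Finite barriers are reduced. A subsequential limit is a reduced barrier $(L,F)$ in which $L$ is a bi-infinite path. Write $L=\partial V$ with $V$ a union of regions. Then $V\sd F$ has closed boundary and contains some but not all of the $K_R$, contradicting (1).
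\end{proof}

We next show that barriers are tree-like. The \textbf{incidence graph} of a pair $(L,F)$ has as its nodes the edges of $L$, their ends in $T$, and the vertices of $F$. An edge of $L$ is adjacent to its two ends and to those of its endpoints that lie in $F$. Two vertices of $F$ are adjacent if they are adjacent in $\GG$.

A \textbf{bridge} is an edge of $L$ that has no endpoint in $F$ and lies on no cycle of the incidence graph. A \textbf{knot} is a finite pair $(L,F)$ with $F\ne\emptyset$ whose incidence graph is connected and which has no bridges. A knot is \textbf{present} if the strong boundary of $F$ is closed and so is every edge of $L$ with no endpoint in $F$. From now on we work at the parameter $p$.

\begin{lemma}\label{lem:knots}
There are $\delta_k\to0$ such that, for every node $v$,
\[
\sum_{\text{knots }(L,F)\text{ containing }v}(1+|L|)^3\,\P\bigl((L,F)\text{ is present}\bigr)\le\delta_k.
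\]
\end{lemma}

\begin{proof}
Let $(L,F)$ be a knot with $|F|=s$. Call the line $(P,R)$ \emph{active} if one of its edges has its endpoint in $R$ belonging to $F$. There are at most $ws$ active lines.

We claim that every $e\in L$ lies on an active line. Suppose that neither of the lines $(P,R)$ and $(P,R')$ through $e$ is active. Deleting $e$ splits the tree of $P$ into a left and a right half, and every other line of $P$ lies in one half. Call each region, and each block other than $P$, \emph{middle} if it is reached from $P$ in the Bass--Serre tree through $R$ or $R'$. Otherwise call it \emph{left} or \emph{right}, according to the line of $P$ through which it is reached. This divides the nodes other than $e$ into three classes. Since the two lines are inactive, nodes of different classes are never adjacent. So $e$ is a bridge, which proves the claim.

The union of the active lines is a forest with at most $2ws$ ends, so it has at most $2ws$ vertices of degree three. Call an edge of $L$ \emph{special} if it meets such a vertex, has an endpoint in $F$, or equals or meets $v$. There are at most $Cs$ special edges. Every other edge of $L$ lies on exactly one active line and, as it lies on a cycle, both its ends have degree two in $L$. The non-special edges therefore form at most $Cs$ \emph{segments}, each of which follows a single line and runs between two special edges.

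The knot is thus a connected union of at most $Cs$ atoms, each of which is a vertex of $F$, a special edge or a segment. List the atoms along a spanning tree, starting at $v$. Given its parent, there are at most $Ck$ choices for an atom, together with a length if it is a segment. Since $\sum_n(3/4)^n<\infty$, the sum of $(3/4)^{|L|}$ over the knots containing $v$ with $|F|=s$ is at most $(Ck)^{Cs}$.

By \eqref{eq:droplet}, such a knot is present with probability at most $\eps^s2^{ws-|L|}$. The sum in the lemma is therefore at most $C\sum_{s\ge1}\eps^s(Ck)^{Cs}$, which tends to $0$ as $k\to\infty$.
\end{proof}

Delete all bridges from the incidence graph of a reduced barrier, and call the resulting components \textbf{cells}. Almost surely, every cell of every reduced barrier is finite. To see this, take a finite connected part of an infinite cell. Add a cycle through each of its edges that has no endpoint in $F$. Then add every component of $F$ that the result meets or is adjacent to; these components are finite. This produces arbitrarily large present knots with a common node, which Lemma~\ref{lem:knots} and the Borel--Cantelli lemma exclude.

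So each cell is a single vertex of $T$ or a present knot. The cells and the bridges are themselves barriers, and their sets $L\sd\partial F$ are pairwise disjoint. Each component of the incidence graph is a tree of cells joined by bridges.

\subsection{There are no barriers at the threshold}

The final step compares two kinds of branching. By the Harris inequality, barriers leave a vertex in three directions with probability at least of order $x^3$, where $x$ is a one-arm probability. A trifurcation count, as in \cite{BK}, shows that at $p$ such vertices must be paid for by knots with three arms. By the BK inequality, these have probability only of order $\delta_kx^3$.

\begin{proof}[Proof of Theorem~\ref{thm:hanging}]
Let $\mathscr H(u)$ be the event that $\omega_p$ has a barrier whose only source is $u$, and let $x=\max_u\P(\mathscr H(u))$. It suffices to prove that $x=0$. Indeed, in a barrier as in Lemma~\ref{lem:basic}(2), a component of the incidence graph that meets $L$ is infinite, so it contains a bridge. Either side of this bridge is a barrier with one source.

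By compactness, $\mathscr H(u)$ is a decreasing intersection of decreasing events that depend on finitely many edges. So the BK inequality applies to these events. Call a vertex $v$ of $T$ \emph{marked} if there are a knot containing $v$, and vertices $v_1,v_2,v_3$ adjacent to the knot in $T$, such that the presence of the knot and the events $\mathscr H(v_1),\mathscr H(v_2),\mathscr H(v_3)$ occur disjointly. In addition, mark each vertex independently with a small probability $\sigma>0$. By the BK inequality and Lemma~\ref{lem:knots}, each vertex is marked with probability at most
\[
\mu:=C\delta_kx^3+\sigma.
\]

\emph{On $\mathscr H(u)$, the class of $u$ under $\sim_p$ almost surely contains a marked vertex.} Take a reduced barrier whose only source is $u$, and root its tree of cells at the cell containing $u$. The \emph{entrance} of the root is $u$, and the entrance of any other cell is the end in that cell of the bridge to its parent. Summing the degrees in $L$ over the vertices of $T$ in a cell shows that every cell has an odd number of children. A cell together with all its descendants forms a barrier whose only source is its entrance.

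Walk down the tree from the root. If the current cell is a single vertex, or a knot with one child, move to a child. The cell and the bridge just crossed form a finite barrier, which shows that the two entrances are equivalent. If we reach a knot with at least three children, its entrance is marked. Otherwise the class of $u$ is infinite, and it contains one of the independently marked vertices.

Let $y$ be the maximum, over vertices $u$ and branches at $u$, of the probability that $u$ is equivalent to a marked vertex of that branch. We have shown that
\begin{equation}\label{eq:xy}
x\le\mu+3y.
\end{equation}

\emph{We have $y^3\le C\mu$.} Call $u$ a \emph{fork} if it is equivalent to a marked vertex in each of its three branches. By \eqref{eq:branch}, the bound $p\le9/10$ and the Harris inequality, each of these three events has probability at least $cy$. By the Harris inequality again, $u$ is a fork with probability at least $(cy)^3$.

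For $p<t<1$, define $t$-forks in the same way using $\sim_t$, keeping the marks unchanged. The classes of $\sim_t$ are finite. The $t$-forks in a class are branch points of the subtree spanned by its marked vertices, so they are no more numerous than these vertices. By mass transport, $u$ is a $t$-fork with probability at most $C\mu$. Almost surely, every finite barrier of $\omega_p$ is a barrier of $\omega_t$ for some $t>p$. Letting $t\downarrow p$ shows that $u$ is a fork with probability at most $C\mu$, as required.

Substituting into \eqref{eq:xy} and letting $\sigma\downarrow0$ gives $x\le C\delta_k^{1/3}x$. For large $k$ this forces $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
If $\Gamma$ is one-ended and has no hanging surface, then it is an obstacle by Proposition~\ref{prop:nohanging} and Theorem~\ref{thm:taut}. If $\Gamma$ has more than one end, then its Cayley graphs have uniqueness at $p_u=1$. If $\Gamma$ has a hanging surface, then Theorem~\ref{thm:hanging} applies.
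\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fmsf}]
Carry out the construction with $\Sigma$ a torus with one boundary component and $\Gamma=Q$. Then $m=1$, and $\GG$ is a Cayley graph of the finitely presented group
\[
\Gamma'=\langle a,b\rangle*_{[a,b]=c}\bigl(\langle c\rangle\times\mathbb F_k\times\Z^3\bigr).
\]
At $p$, all the $K_R$ are connected and all components of $\Fin$ are finite, so there is a unique infinite cluster. By Lemma~\ref{lem:HP}, there is no unique infinite cluster below $p$. Hence $p_u(\GG)=p\le9/10$, and there is uniqueness at $p_u$.

If the free minimal spanning forest of $\GG$ were connected, it would give a treeing of a free probability-measure-preserving action of $\Gamma'$. Treeability passes to subgroups. But $\Gamma'$ contains $\mathbb F_2\times\Z$, which is nonamenable with fixed price one and so has no treeable free action \cite{Gab}. By ergodicity, the forest is almost surely disconnected.
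\end{proof}

{\footnotesize
\begin{thebibliography}{99}
\bibitem{BB} E.~Babson and I.~Benjamini. Cut sets and normed cohomology with applications to percolation. \emph{Proc. Amer. Math. Soc.} 127, 1999.
\bibitem{BV} M.~Bekka and A.~Valette. Group cohomology, harmonic functions and the first $L^2$-Betti number. \emph{Potential Anal.} 6, 1997.
\bibitem{BLS} I.~Benjamini, R.~Lyons and O.~Schramm. Percolation perturbations in potential theory and random walks. In \emph{Random Walks and Discrete Potential Theory}, Cambridge University Press, 1999.
\bibitem{BS96} I.~Benjamini and O.~Schramm. Percolation beyond $\Z^d$, many questions and a few answers. \emph{Electron. Comm. Probab.} 1, 1996.
\bibitem{BSsq} I.~Benjamini and O.~Schramm. Random walks and harmonic functions on infinite planar graphs using square tilings. \emph{Ann. Probab.} 24, 1996.
\bibitem{BS01} I.~Benjamini and O.~Schramm. Percolation in the hyperbolic plane. \emph{J. Amer. Math. Soc.} 14, 2001.
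\bibitem{Bow} B.~Bowditch. Splittings of finitely generated groups over two-ended subgroups. \emph{Trans. Amer. Math. Soc.} 354, 2002.
\bibitem{BK} R.~Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121, 1989.
\bibitem{CMP} E.~Cs\'oka, P.~Mester and G.~Pete. Quantitative indistinguishability and sparse and dense clusters in factor of IID percolations. arXiv:2512.07740.
\bibitem{DERST} S.~Diskin, P.~Easo, R.~Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.
\bibitem{DS} M.~Dunwoody and E.~Swenson. The algebraic torus theorem. \emph{Invent. Math.} 140, 2000.
\bibitem{Fol} H.~F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Springer, 1985.
\bibitem{Fra} M.~Fr\k{a}czyk. Infinitesimal containment and sparse factors of iid. arXiv:2512.09301.
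\bibitem{Gab} D.~Gaboriau. Co\^ut des relations d'\'equivalence et des groupes. \emph{Invent. Math.} 139, 2000.
\bibitem{GTD} D.~Gaboriau and R.~Tucker-Drob. Approximations of standard equivalence relations and Bernoulli percolation at $p_u$. \emph{C. R. Math. Acad. Sci. Paris} 354, 2016.
\bibitem{HPS} O.~H\"aggstr\"om, Y.~Peres and R.~Schonmann. Percolation on transitive graphs as a coalescent process: relentless merging followed by simultaneous uniqueness. In \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.
\bibitem{HH} J.~Hermon and T.~Hutchcroft. Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution. \emph{Invent. Math.} 224, 2021.
\bibitem{HP} T.~Hutchcroft and M.~Pan. Percolation at the uniqueness threshold via subgroup relativization. arXiv:2409.12283.
\bibitem{KT} A.~Kechris and T.~Tsankov. Amenable actions and almost invariant sets. \emph{Proc. Amer. Math. Soc.} 136, 2008.
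\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.
\bibitem{LPS} R.~Lyons, Y.~Peres and O.~Schramm. Minimal spanning forests. \emph{Ann. Probab.} 34, 2006.
\bibitem{LS} R.~Lyons and O.~Schramm. Indistinguishability of percolation clusters. \emph{Ann. Probab.} 27, 1999.
\bibitem{NS} C.~Newman and L.~Schulman. Infinite clusters in percolation models. \emph{J. Statist. Phys.} 26, 1981.
\bibitem{OAIcrit} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, github.com/openai/math, 2026.
\bibitem{OAIpu} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, github.com/openai/math, 2026.
\bibitem{Peres} Y.~Peres. Percolation on nonamenable products at the uniqueness threshold. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36, 2000.
\bibitem{Sch} R.~Schonmann. Percolation in $\infty+1$ dimensions at the uniqueness threshold. In \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.
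\bibitem{SS} P.~Scott and G.~Swarup. Regular neighbourhoods and canonical decompositions for groups. \emph{Ast\'erisque} 289, 2003.
\end{thebibliography}
}

\end{document}
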